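# Critical phenomena in 2+1-dimensional scalar field collapse: a proof of universality and scaling

Claude

*Autonomous unpublished manuscript*

## Abstract

Type II critical collapse is explained by a self-similar attractor of codimension one, but for the massless scalar field this explanation has rested on simulations and linear perturbation theory. We prove it for the circularly symmetric scalar field in 2+1 dimensions with negative cosmological constant, for smooth data of any size. The main step is an exact ordinary differential equation for the redshift of the center. The critical solution is Garfinkle's $n=2$ solution, which attracts a hypersurface separating two open sets of collapsing data. Along every family crossing this hypersurface transversally, the peak central curvature scales as $|p-p_*|^{-8/3}$ on one side, and an invariantly defined horizon mass scales as $|p-p_*|^{8/11}$ on the other. We also show that, for smooth data on a bounded cone, locally naked singularities form only a meager subset of the threshold of collapse.

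## 1. Introduction

We first say what has to be proved, and then what was known.

### 1.1 Definition of the problem

Choptuik [1] found that fine-tuning one parameter $p$ of the initial data produces a universal self-similar spacetime and power laws in $p-p_*$. The accepted explanation [2], reviewed in [3, 4], has three parts:

1. A self-similar solution attracts a hypersurface in the space of data.
2. Nearby evolutions leave that solution in a universal way, up to an overall length.
3. This length is proportional to $|p-p_*|^\gamma$, where $1/\gamma$ is the growth rate of the single unstable mode.

We prove all three for the nonlinear Einstein-scalar equations in 2+1 dimensions with $\Lambda<0$. As in [3], a critical surface means a boundary between two basins of attraction. Both of our basins lead to collapse, as they do in the simulations of [9].

### 1.2 Historical introduction

In 3+1 dimensions the existence of Choptuik's solution has a computer-assisted proof [5], but its role as an attractor is known only numerically. The rigorous thresholds of [13] consist of extremal black holes and are not self-similar.

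Pretorius and Choptuik [6] found a continuously self-similar critical solution in 2+1 dimensions, with $\gamma=1.2\pm0.05$. Garfinkle [7] constructed exact solutions for $\Lambda=0$, labeled by an integer $n$. Garfinkle and Gundlach [8] showed that the $n$th has $n-1$ growing modes. The $n=2$ solution has one, with growth rate $3/4$, but the simulations were fitted better by $n=4$.

Jałmużna, Gundlach and Chmaj [9] conjectured that $\Lambda<0$ turns the $n=4$ solution into an analytic solution with one growing mode. They also saw that mass scaling comes from the leading correction in $\Lambda$. In their simulations the curvature blows up on both sides of $p_*$: monotonically on one side, and after a maximum and a minimum on the other.

Cicortas [10] proved a mass gap and weak cosmic censorship for this system. Cicortas and Rodnianski [11] then constructed particular $C^3$ families crossing the threshold of collapse at locally naked singularities, modeled on the Garfinkle solutions with $n\ge4$. They proposed that such singularities form a threshold of codimension one. Their main theorem concerns these particular families and gives no scaling law.

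To my knowledge, neither universality nor type II scaling has been proved before for smooth scalar field data.

### 1.3 Plan of this paper

Section 2 defines the system and states the results. Section 3 proves them. Section 4 applies the same method to naked singularities, and Section 5 lists what remains open.

## 2. The phenomena

This section fixes the notation and states the theorems on the critical surface.

### 2.1 Definition of the system

Put $k=-\Lambda>0$. The equations are $R_{ab}=\nabla_a\phi\nabla_b\phi-2kg_{ab}$ and $\Box\phi=0$. We use ingoing coordinates,

$$ds^2=2e^\beta\,dv\,dr-2\lambda e^\beta\,dv^2+r^2d\theta^2 .$$

The curves of constant $v$ are the ingoing rays, and $D=\partial_v+\lambda\partial_r$ differentiates along outgoing rays. Define

$$\zeta=r\phi_r,\qquad I=\sqrt r\,D\phi,\qquad z=kre^\beta,\qquad \omega=D\beta+z .$$

The field equations give

$$\beta_r=\frac{\zeta^2}{r},\qquad \lambda_r=z,\qquad I_r=-\frac{\lambda\zeta}{2r^{3/2}},\qquad \omega_r=-\frac{I\zeta}{r^{3/2}}+ke^\beta, \tag{1}$$

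$$D\zeta=\Big(\frac{\lambda}{2r}-z\Big)\zeta-\frac{I}{2\sqrt r},\qquad D\lambda=\omega\lambda-I^2 , \tag{2}$$

and $\partial_rD=D\partial_r+z\partial_r$. A circle is trapped if $\lambda<0$. The mass $M=kr^2-2\lambda e^{-\beta}$ equals $-1$ at a regular center and obeys

$$M_r=2\lambda e^{-\beta}\zeta^2/r,\qquad DM=2e^{-\beta}I^2 . \tag{3}$$

We label an outgoing ray by the value $u$ of $v$ at which it leaves the center. In coordinates $(u,v)$ one has $r_{uv}<0$, hence $r_u<0$. So $r$ is a valid coordinate on ingoing rays, also in trapped regions.

A *datum* is a smooth function $\phi_0(v)$, $0\le v\le v_1$, on the cone $u=0$, where $v$ is an affine parameter. The radius of the cone solves

$$r_0''=-r_0\phi_0'^2,\qquad r_0(0)=0,\quad r_0'(0)=1,$$

and we require $r_0>0$ for $v>0$. On the cone, $\lambda=r_0'$, $\omega=0$ and $e^{-\beta}=\frac12+k\int_0^v r_0$. The development does not reach infinity, so no boundary condition enters.

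We use two known facts.

**(F1)** The standard local theory (see [10], which follows [12]). There is a smooth maximal development, which depends smoothly on the datum on compact subsets. A solution on a characteristic rectangle where $r$ is bounded above and away from zero extends smoothly to the closure of the rectangle.

**(F2)** The mass gap [10]. If the center has a first singular point, then $M\to0$ along its past light cone.

We write $f\lesssim g$ for $f\le Cg$, $f\asymp g$ for bounds in both directions, and $f\simeq g$ for $f/g\to1$.

### 2.2 The critical surface

The dynamics is governed by two functions of $v$:

$$A(v)=\lim_{r\to0}\lambda(v,r),\qquad a(v)=\sqrt{r_0}\,\phi_0'+\int_0^{r_0}\frac{S\zeta}{2r^{3/2}}\,dr,\qquad\text{where } S=\lambda-A=\int_0^rz\,dr .$$

At a regular center $e^\beta=2A$, so the central proper time is $t=2T$ with $T=\int A\,dv$. Thus $A$ measures the redshift of the center. The function $a$ is the ingoing radiation, corrected for the backscatter caused by $\Lambda$. We write $\phi_c$ for the field at the center, where the Ricci scalar is $R=-6k-(d\phi_c/dt)^2$.

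**Theorem 1 (reduction).** *For every datum, $A$ and $a$ are $C^1$ on $(0,v_1]$, and*

$$A'=-a^2-\kappa A,\qquad A(0)=1, \tag{4}$$

*with $\kappa\ge0$ bounded. The functions $A,a,a',\kappa$ are jointly continuous in $v$ and the datum. The center becomes singular exactly at the first zero $v_s$ of $A$. The ray $v$ contains trapped circles exactly when $A(v)<0$.*

Suppose $v_s<v_1$. We say the singularity has *order one* if $a(v_s)\ne0$, and *order two* if $a(v_s)=0\neq a'(v_s)$. By (4), in both cases every later ray contains trapped circles.

Garfinkle's solution $\mathcal G_n$ is $ds^2=-\Omega^2dU\,dV+r^2d\theta^2$ on $U\le V<0$, with $c^2=1-\frac1{2n}$ and

$$r=V-U,\qquad \phi=\mp2c\ln\big(\sqrt{-U}+\sqrt{-V}\big),\qquad \Omega^2=4\left[\frac{(\sqrt{-U}+\sqrt{-V})^4}{16\,UV}\right]^{c^2}. \tag{5}$$

The solution $\mathcal G_1$ is the contracting flat Friedmann universe. For a general solution we put $U=T(u)$ and $V=T(v)$.

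**Theorem 2 (universality).** *Let the singularity have order $n\in\{1,2\}$, and set $T=0$ there. Divide $U$, $V$ and $r$ by a length tending to zero. Then $\Omega^2$ and the first derivatives of $r$ and $\phi$ converge to those of $\mathcal G_n$, locally uniformly on $U\le V<0$. The upper sign in (5) applies if $a>0$ just before $v_s$.*

*Data of order one form an open set. Data of order two, free of trapped circles, exist for every $\Lambda<0$.*

Now take a smooth family of data with parameter $p\in\mathbb R^m$. Suppose $p_*$ has order two, with singular time $v_*$ and $\alpha=a'(v_*)$. For $p$ near $p_*$, the function $a$ has a unique zero $v_c(p)$ near $v_*$. We define

$$\varepsilon(p)=A(v_c),\qquad L=(3|\varepsilon|/\alpha^2)^{1/3}.$$

We also need two universal functions, defined for $s<\pm1$:

$$f_\pm(s)=\sqrt3\int_{-\infty}^s\frac{\pm1+2x^3}{(\pm1-x^3)^2}\,\frac{dx}{\sqrt{T_\pm(s)-T_\pm(x)}},\qquad T_\pm(s)=\pm s-\frac{s^4}4 . \tag{6}$$

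We shall see that $f_+$ has exactly one zero. Let $f_{\max}$ be the maximum of $|f_+|$ before that zero.

**Theorem 3 (scaling).** *Fix a sufficiently small neighborhood of $v_*$, and let $p\to p_*$.*

*(i) The function $\varepsilon$ is differentiable at $p_*$, with derivative $\ell(\partial_p\phi_0)$. Here $\ell$ is a nonzero linear functional determined by the critical datum. If this derivative is nonzero, $\{\varepsilon=0\}$ is near $p_*$ a $C^1$ hypersurface of data of order two. For $\varepsilon\ne0$ the singularity has order one, and $\phi_c\to\operatorname{sgn}(\alpha\varepsilon)\,\infty$.*

*(ii) With $\pm=\operatorname{sgn}\varepsilon$, locally uniformly in $s<\pm1$,*

$$2|\varepsilon|L\,\frac{d\phi_c}{dt}(v_c+Ls)\to\operatorname{sgn}(\alpha)f_\pm(s).$$

*For $\varepsilon>0$, the maximum of the central curvature before $d\phi_c/dt$ first vanishes is*

$$|R|_{\max}\simeq\tfrac14f_{\max}^2\,(\alpha^2/3)^{2/3}\,\varepsilon^{-8/3}. \tag{7}$$

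*(iii) The apparent horizon $\lambda=0$ is spacelike for $\varepsilon>0$. For $\varepsilon<0$ it has a point where it is null, and the mass at any such point is*

$$M\simeq k\,(12/\alpha^2)^{2/11}\left(\frac{11|\varepsilon|}{4k}\right)^{8/11}. \tag{8}$$

For a transversal one-parameter family, $|\varepsilon|\simeq C|p-p_*|$. Hence $|R|_{\max}\propto|p-p_*|^{-2\gamma}$ and $M\propto|p-p_*|^{\gamma_M}$, with $\gamma=4/3$ and $\gamma_M=8/11$.

### 2.3 Comparison with simulations

The null point in (iii) is where the horizon momentarily stops growing. It replaces the slicing-dependent "earliest" marginally trapped circle used in [9].

| | $\gamma$ | $\gamma_M$ |
|---|---|---|
| Simulations [9] | $1.23(4)$ | $0.68(4)$ |
| Conjecture [9], $n=4$ | $8/7\approx1.14$ | $16/23\approx0.70$ |
| Linear theory at $\Lambda=0$ [8], $n=2$ | $4/3$ | – |
| Theorem 3 | $4/3\approx1.33$ | $8/11\approx0.73$ |

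The function $f_-^2$ grows monotonically. The function $f_+^2$ passes through a maximum and a zero before it diverges. This is the distinction by which [9] define $p_*$. I do not prove that the families simulated there have order two. If they do, and are transversal, their exponents must tend to those of Theorem 3 under further fine-tuning.

## 3. The basic scenario

We first derive two exact identities valid for all data. The scaling laws in terms of $\varepsilon$ follow from them. The last subsection relates $\varepsilon$ to $p-p_*$.

### 3.1 Reduction to an ordinary differential equation

**Lemma 1.** *Every ingoing ray reaches $r=0$. One has $A>0$ while the center is regular, and $A\le0$ afterwards.*

*Proof.* Since $\beta$ increases outwards, $e^\beta\le2$. So $\lambda$ varies by at most $kr^2$ inside radius $r$, and $A$ is a uniform limit on rays that reach $r=0$. At a regular center, $A=e^\beta/2>0$.

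Suppose the center first becomes singular at $v_s$. From $\lambda\le r_0'\le1$ we get $r\le v-u$, so the ray $v_s$ reaches $r=0$. On it $\lambda\ge0$, so (F2) and (3) give $M\ge0$ there and on all later rays. This means $\lambda\le kr^2$, or $D(1/r)\ge-k$. Hence $r\to0$ as $u\to v_s$ on every later ray that survives so long. (This collapse of the future light cone is due to [10].)

A ray that ends at smaller $u$ also ends at $r=0$. Otherwise $r$ would be bounded below between that ray and the ray $v_s$, because $r$ is concave in the affine parameter of outgoing rays. Then (F1) would extend the ray. ∎

On each ray define

$$B=\int_r^{r_0}\frac{\zeta^2}{r}dr,\qquad y=\int_r^{r_0}\frac{\zeta}{2r^{3/2}}dr,\qquad \sigma=\int_0^r\frac{S\zeta}{2r^{3/2}}dr .$$

Then (1) gives

$$I=a+Ay-\sigma . \tag{9}$$

We have no bound on $B$. However, $e^\beta\le2e^{-B}$, so $e^\beta(1+B)\lesssim e^{\beta/2}$. Also $\int_0^re^\beta\zeta^2\,dr/r\le e^{\beta}$. The Cauchy–Schwarz inequality gives, in turn,

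$$|y|\le\tfrac12\sqrt{B/r},\quad S\le\tfrac12kr^2e^\beta,\quad |\sigma|\lesssim r^{3/2}e^\beta,\quad |I|\lesssim\sqrt{\frac{1+B}r},\quad |\omega|\lesssim\frac{1+B}r . \tag{10}$$

The constants depend only on upper bounds for $k$, $v_1$ and $|\phi_0'|$.

*Proof of Theorem 1.* Put $\omega^0=\omega-Ay^2$. Substituting (9) and $\lambda=A+S$ into (2), the terms in $A^2$ cancel:

$$D\lambda=\omega^0S-(a-\sigma)^2+A\,\big[\omega^0+Sy^2-2(a-\sigma)y\big].$$

The bracket vanishes at $r_0$. By (1), its $r$-derivative is $ke^\beta(1+ry^2)$. By (10), $\partial_v\lambda=D\lambda-\lambda z$ therefore converges uniformly as $r\to0$. This proves (4), with

$$\kappa=k\int_0^{r_0}e^\beta(1+ry^2)\,dr . \tag{11}$$

To differentiate $a$, we treat the more general function

$$a(v,\tau)=\sqrt{\tau+r_0}\,\phi_0'+\tfrac12\int_0^{r_0}\Psi\,dr,\qquad \Psi=\frac{S\zeta}{(\tau+r)^{3/2}},\quad\tau\ge0,$$

so that $a(v)=a(v,0)$. From $\partial_rD\lambda=z(\lambda/r+\omega)$ we get

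$$DS=\int_0^rz(\lambda/r+\omega)\,dr=O(re^{\beta/2}).$$

Using (2) and (10), at fixed $\tau$,

$$D\Psi+z\Psi=\frac{1}{(\tau+r)^{3/2}}\left[\zeta\,DS+\frac{S\lambda\zeta}{2r}-\frac{SI}{2\sqrt r}-\frac{3S\lambda\zeta}{2(\tau+r)}\right]=O\!\left(\frac{e^{\beta/2}(1+|\zeta|)}{\sqrt r}\right).$$

The integral of this majorant over $(0,\rho)$ is $O(\sqrt\rho)$. Insert a smooth cutoff $\chi(r/\rho)$ vanishing near $r=0$. Then

$$\partial_v\int\chi\Psi\,dr=\int\chi\,(D\Psi+z\Psi)\,dr+\rho^{-1}\int\lambda\chi'\Psi\,dr,$$

and the last term is $O(\sqrt\rho)$ as well. So $\partial_v\int\Psi\,dr=\int(D\Psi+z\Psi)\,dr$.

All these integrals converge uniformly at $r=0$. The region $r\ge\rho$ is compact, so (F1) applies to it. Hence $A$, $\kappa$, $a(v,\tau)$ and $\partial_va(v,\tau)$ are continuous in $v>0$, $\tau\ge0$ and the datum. The remaining claims follow from Lemma 1 and $\lambda=A+S$. ∎

The same estimates give, for $v$ bounded away from zero,

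$$|a(v,\tau)-a(v)|\lesssim\tau,\qquad |A-r_0'|+\|a-\sqrt{r_0}\,\phi_0'\|_{C^1}\lesssim k . \tag{12}$$

### 3.2 The field at the center

The classical Abel formula for cylindrical waves has an exact counterpart for $\Lambda<0$.

**Lemma 2.** *Let $\bar v<v_s$ and $\tau=T(\bar v)-T(v)$. Then*

$$\frac{d\phi_c}{dT}(\bar v)=\phi_0'(0)+\int_0^{\bar v}\partial_v\!\left[\frac{a(v,\tau)}{A(v)}\right]\frac{dv}{\sqrt\tau}, \tag{13}$$

*where $\partial_v$ is taken at fixed $\tau$.*

*Proof.* Let $G=\sqrt{1+r/\tau}$ and

$$\Theta=G\,D\phi\,dv+G^{-1}\phi_r\,(dr-\lambda\,dv).$$

The wave equation reads $\partial_rD\phi=-(D\phi+\lambda\phi_r)/2r$. It gives

$$d\Theta=\Big[G_rD\phi-\phi_rD(G^{-1})-\frac{G-G^{-1}}{2r}(D\phi+\lambda\phi_r)\Big]dr\wedge dv=-\frac{\Psi}{2\sqrt\tau}\,dr\wedge dv .$$

Here we used $D\tau=-A$ and $Dr=A+S$. On the center $\Theta=d\phi_c$, and on the initial cone $\Theta=G\phi_0'dv$. Its integral along the ray $v$ tends to zero as $v\to\bar v$. By Stokes' theorem,

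$$\phi_c(\bar v)=\phi_0(0)+\int_0^{\bar v}a(v,\tau)\,\tau^{-1/2}\,dv .$$

Take $\tau$ as the integration variable and differentiate with respect to $T(\bar v)$. The endpoint $v=0$ contributes $\phi_0'(0)$. ∎

Consider the family of Theorem 3, and put

$$w=v-v_c,\qquad\delta=|w|+|\varepsilon|^{1/3}.$$

By Theorem 1, as $\delta\to0$ and $p\to p_*$,

$$a=\alpha w+o(\delta),\qquad A=\varepsilon-\tfrac13\alpha^2w^3+o(\delta^3),\qquad A'=-\alpha^2w^2+o(\delta^2). \tag{14}$$

Fix $\eta>0$ and suppose $A\ge\eta\delta^3$ at $\bar v$. By (4) and (14), all earlier $v$ satisfy $A\asymp\delta^3$ and $\tau\asymp\delta^3(\bar v-v)\lesssim\delta^4$. Hence $a(v,\tau)=\alpha w+o(\delta)$ and $\partial_va(v,\tau)=\alpha+o(1)$.

The integrand of (13) is thus $O(\delta^{-9/2}(\bar v-v)^{-1/2})$. Values of $v$ at a fixed distance from $v_c$ contribute $O(1)$. Rescale $w$ by $\delta(\bar v)$ and apply dominated convergence. Uniformly where $A\ge\eta\delta^3$, we get

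$$\frac{d\phi_c}{dT}=J(\varepsilon,w)+o(\delta^{-4}),\qquad J=\int_{-\infty}^w\partial_x\!\left[\frac{\alpha x}{\varepsilon-\alpha^2x^3/3}\right]\frac{dx}{\sqrt{\varepsilon(w-x)-\alpha^2(w^4-x^4)/12}} . \tag{15}$$

The substitution $w=Ls$ gives $J=\operatorname{sgn}(\alpha)f_\pm(s)/(|\varepsilon|L)$.

For $\varepsilon=0$ we have $T\simeq-\alpha^2w^4/12$, and so $a/A\simeq\pm c|T|^{-1/2}$ with $c^2=3/4$. Since $\int_{-\infty}^T|T'|^{-3/2}(T-T')^{-1/2}dT'=2/|T|$, (15) becomes

$$d\phi_c/dT\simeq\pm c/|T| . \tag{16}$$

For order one, put $w=v-v_s$. Then $A\simeq-a(v_s)^2w$, $A'\simeq-a(v_s)^2$ and $\tau\asymp|w|(\bar v-v)$. The integrand of (13) is $O(|w|^{-5/2}(\bar v-v)^{-1/2})$. The same limit gives (16) with $c^2=1/2$.

### 3.3 Self-similarity

We now evolve sideways from the center, as is also done in [11]. Put $\xi=V-U$. The flat-space wave with central value $\phi_c(T)$ is

$$\phi^\flat=\frac2\pi\int_0^{\pi/2}\phi_c(U\cos^2\vartheta+V\sin^2\vartheta)\,d\vartheta .$$

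It solves $\phi^\flat_{UV}=(\phi^\flat_V-\phi^\flat_U)/2\xi$.

**Lemma 3.** *Take a segment of the center of length $\rho$ in $T$, on which $A\ge A_{\min}>0$. Suppose $\rho^2/A_{\min}$ is small. In the characteristic triangle over this segment,*

$$|r_V-1|+|r_U+1|\lesssim\frac{\xi^2}{A_{\min}},\qquad |\partial(\phi-\phi^\flat)|\lesssim\frac{\rho^2}{A_{\min}}\sup\Big|\frac{d\phi_c}{dT}\Big| .$$

*Proof.* From $A\le Dr\le A+kr^2$ and $r\le v_1$ we get $r\asymp\xi$. The first bound then follows from $r_V=1+S/A$ and $-r_U=\exp\int_u^vz\,dv$.

So $\phi$ solves the flat equation with a source $E$, where $|E|\lesssim\xi|\partial\phi|/A_{\min}$. The difference $\psi=\phi-\phi^\flat$ has vanishing gradient at the center, and

$$(\sqrt\xi\,\psi_V)_U=-\frac{\psi_U}{2\sqrt\xi}+\sqrt\xi\,E,\qquad (\sqrt\xi\,\psi_U)_V=\frac{\psi_V}{2\sqrt\xi}+\sqrt\xi\,E .$$

Let $P=\sup\max(|\psi_U|,|\psi_V|)/\xi$, which is finite by smoothness. Integration from the center gives

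$$P\le\tfrac13P+C\frac{\rho}{A_{\min}}\big(\sup|d\phi_c/dT|+\rho P\big).$$

Absorbing the terms in $P$ proves the second bound. ∎

*Proof of Theorem 2.* A compact rescaled triangle at distance $\delta$ from $v_s$ has $\rho\asymp\delta^{2n}$ and $A_{\min}\asymp\delta^{2n-1}$. Lemma 3 and (16) give the convergence of $\partial r$ and $\partial\phi$. The flat wave with central value $\mp c\ln|T|$ is (5), up to a constant. The convergence of $\Omega^2$ follows from

$$\Omega^2=4|r_U|\exp\int_0^r\zeta^2\,\frac{dr}r,\qquad\zeta=\frac{r\phi_U}{r_U}.$$

A zero of $A$ with $a\neq0$ is simple, so order one is an open condition.

For existence, take $\phi_0'=p(1-v)$. By Sturm comparison there is a first $p_0>0$ with $r_0'(1)=0$. There $r_0>0$ on $(0,1]$, and $r_0'(1)$ changes sign at $p_0$. Take $v_1$ slightly larger than 1 and $k$ small.

By (12), $a$ has a simple zero $v_c=1+O(k)$, and $A(v_c)=r_0'(1)+O(k)$. So $A(v_c)=0$ for some $p$ near $p_0$. By (4) this is the first zero of $A$, and the datum has order two. Since $r_0'(v_c)=S(v_c,r_0)>0$, the datum is untrapped if we cut it off slightly beyond $v_c$. Rescaling lengths gives every $k>0$. ∎

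### 3.4 Curvature scaling

*Proof of Theorem 3(ii).* The convergence statement is (15). To find the shape of $f_\pm$, write (6) as

$$f_\pm=\int_0^\infty q_\pm(T_\pm-\tau)\,\frac{d\tau}{\sqrt\tau},\qquad q_\pm=\sqrt3\,\frac{\pm1+2s^3}{(\pm1-s^3)^3},$$

where $q_\pm$ is regarded as a function of $T_\pm(s)$. The function $q_-$ is negative and decreasing, and hence so is $f_-$.

The function $q_+$ is negative for $s<-2^{-1/3}$. So $f_+<0$ there, and $f_+\to0$ as $s\to-\infty$. For larger $s$, $q_+$ is positive and increasing. Its positive part then contributes an increasing amount to $f_+$, which diverges as $s\to1$. Its negative part contributes an amount of decreasing size. Hence $f_+$ has exactly one zero, and changes sign there.

For $\varepsilon>0$ and $s\le-1$ we have $|J|\asymp\delta^{-4}$, so the error in (15) creates no earlier zero. The same bound shows that the maximum is reached at bounded $s$. Then (7) follows from $R=-6k-(d\phi_c/dt)^2$. ∎

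### 3.5 Mass scaling

The horizon lies far outside the self-similar region, so we must transport the solution along outgoing rays. Fix $K_1$ so that $A\asymp(v_c-v)^3$ for

$$v\le v_+:=v_c-K_1|\varepsilon|^{1/3}.$$

Put $d=v_c-u$, and let $\mathcal O_K$ be the region where $|w|\le d/K$ and $K_1|\varepsilon|^{1/3}\le d/K$.

**Lemma 4.** *For large $K$, $\zeta$ is bounded on $\mathcal O_K$, uniformly for $p$ near $p_*$. Moreover, as $p\to p_*$, $r\to0$ and $\delta^4/r\to0$,*

$$e^\beta\simeq(\alpha^2/12)^{1/4}\,r^{3/4}. \tag{17}$$

*Proof.* An outgoing ray enters $\mathcal O_K$ at $w=-d/K$, where $r\asymp d^4$. There $|\zeta|\le C(K)$, by Lemma 3 and (15) for small $d$, and by (F1) otherwise.

Inside $\mathcal O_K$ we have $|a|\lesssim d/K$ and $|A|\lesssim(d/K)^3$. So $Dr=A+S$ changes $r$ only by a factor $1+O(1/K)$.

Let $\zeta_{\max}$ be the maximum of $|\zeta|$ on the compact part $d\ge d_1>0$ of $\mathcal O_K$. With each point, this set contains the ingoing ray outside that point. Hence $|y|\le\zeta_{\max}r^{-1/2}$, and (2) and (9) give

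$$|D\zeta|\lesssim(|A|/r+r)\,\zeta_{\max}+|a|r^{-1/2}+r .$$

Integration gives $\zeta_{\max}\le C(K)+O(1/K)\zeta_{\max}$. For large $K$ this bounds $\zeta_{\max}$ independently of $d_1$. The bound persists for larger $K$, because $\mathcal O_K$ shrinks.

Now (1) gives $|\omega|\lesssim|a|r^{-1/2}+|A|/r+1$. So $D\beta=\omega-z$ changes $\beta$ by $O(1/K)$ across $\mathcal O_K$.

It remains to evaluate $e^\beta$ at the entry point. Let $d\to0$ and $|\varepsilon|^{1/3}/d\to0$ with $K$ fixed. By (15) and Lemma 3, the solution there converges to $\mathcal G_2$. With $A\simeq\alpha^2|w|^3/3$ and $|V|=\alpha^2w^4/12$, formula (5) gives

$$e^\beta=2A\Big(\frac{r}{16|V|}\Big)^{3/4}\big(1+O(K^{-2})+o(1)\big)=\Big(\frac{\alpha^2}{12}\Big)^{1/4}r^{3/4}\big(1+O(K^{-2})+o(1)\big).$$

Every point with $\delta^4\ll r$ lies in $\mathcal O_K$, with $d\asymp r^{1/4}$. Letting $K\to\infty$ proves (17). ∎

*Proof of Theorem 3(iii).* Integrating (17), and using the monotonicity of $\beta$ at smaller radii, we find

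$$S\simeq\frac{4k}{11}\Big(\frac{\alpha^2}{12}\Big)^{1/4}r^{11/4}\qquad(\delta^4\ll r\ll1). \tag{18}$$

The horizon radius $r_H(v)$ solves $S=-A$, so $r_H\lesssim\delta^{12/11}$. By (1) and (2), $r_H'=I^2/z$. Thus the horizon is spacelike where $I\ne0$ and null where $I=0$.

On the horizon, $|Ay|=S|y|\lesssim r_H^{3/2}$ by (10). Then (9) gives

$$I=a+O(\delta^{18/11})=\alpha w+o(\delta).$$

So every null point has $w=o(L)$. For $\varepsilon>0$ the horizon begins only at $w\simeq L$, and there is no null point. For $\varepsilon<0$ it begins at $w\simeq-L$, and $I$ changes sign between $w=-L/2$ and $w=L/2$. At a null point $S=-A\simeq|\varepsilon|$. Equation (18) and $M=kr_H^2$ give (8). ∎

### 3.6 The distance from the critical surface

We must still show that $\varepsilon$ is linear in $p-p_*$ to leading order. The difficulty is that $A$ depends on the solution at all radii, and perturbations grow without bound near the singularity.

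In this subsection $v<v_+$, and we write

$$\delta=v_c-v,\qquad d=v_c-u,\qquad x=v-u=d-\delta .$$

This $\delta$ is comparable to the earlier one. In coordinates $(u,v)$ put $\nu=-r_u$, $b=\zeta\sqrt{\nu/r}$, $g=\sqrt\nu/2r$ and $H=a+Ay$. The equations become

$$\nu=A(u)\,e^{\int_u^vz\,dv},\qquad r=\int_u^v(A+S)\,dv,\qquad \beta=\ln\frac2{\nu(0,v)}-\int_0^ub^2du,$$

$$S=\int_u^vz\nu\,du,\qquad \sigma=\int_u^vSgb\,du,\qquad y=\int_0^ugb\,du, \tag{19}$$

$$H_u=Agb,\qquad b_v=-gH+g\sigma-\tfrac12zb,$$

and $H=0$ at the center.

We have $|\zeta|\lesssim x/d$. For $\delta\ge d/K$ this follows from Lemma 3, (15) and (F1), and otherwise from Lemma 4. Hence, uniformly for $p$ near $p_*$,

$$A\asymp\delta^3,\quad\nu\asymp d^3,\quad r\asymp d^3x,\quad g\asymp\frac1{d^{3/2}x},\quad|b|\lesssim\frac{\sqrt x}d,\quad|H|\lesssim\delta\sqrt{\frac xd}. \tag{20}$$

A dot denotes a variation of the datum, taken at fixed $(u,v)$. The weights $\delta$ and $d$ are not varied.

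**Lemma 5.** *Suppose $|\dot\phi_0'|\le N$, and $\dot\phi_0'=0$ for $\delta>\delta_1$. (The choice $\delta_1=v_c$ imposes no support condition.) Then, for $v<v_+$,*

$$|\dot A|+\delta^{3/2}\big|\dot a-\sqrt{r_0}\,\dot\phi_0'\big|+\delta^{1/2}\big|\dot A'+2a\sqrt{r_0}\,\dot\phi_0'\big|\lesssim\delta_1^2N .$$

*Proof.* Define

$$X(v)^2=\int_0^vd^4\,\dot b^2\,du,\qquad \Xi(v)=\delta_1^2N+\sup_{[0,v]}\big(|\dot A|+\delta^{3/2}X\big).$$

We bound every variation by $\Xi$, and then close the argument with an energy estimate.

*Step 1: the metric.* Let $\mu=|\dot r/r|+|\dot\nu/\nu|+|\dot\beta|$ and $Q(v)=\sup_ud^2\mu$. From (19) and (20),

$$|\dot S|\lesssim d^4x^2Q,\qquad \int_0^u|b\dot b|\,du\lesssim d^{-2}X,$$

$$\Big|\frac{\dot\nu}\nu-\frac{\dot A}{A}(u)\Big|+\Big|\frac{\dot r}r-\frac1r\int_u^v\dot A\,dv\Big|\lesssim xd\int_u^vQ\,dv. \tag{21}$$

So $Q\lesssim\delta^{-3/2}\Xi+\int_0^vQ$. Gronwall's inequality gives $Q\lesssim\delta^{-3/2}\Xi$.

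*Step 2: the coefficients of (4).* We have $\int_0^u|gb|\,du\lesssim r^{-1/2}$ and $\int_0^ug^2du\le1/4r$. With Step 1 and Cauchy–Schwarz, (19) gives

$$\sqrt r\,|\dot y|\lesssim d^{-2}\delta^{-3/2}\Xi,\qquad|\dot\sigma|\lesssim x^{3/2}d^{5/2}\delta^{-3/2}\Xi .$$

Now $a=\sqrt{r_0}\,\phi_0'+\sigma(0,v)$ and $\kappa=k\int_0^ve^\beta(1+ry^2)\nu\,du$. Hence

$$|\dot a-\sqrt{r_0}\,\dot\phi_0'|+|\dot\kappa|\lesssim\delta^{-3/2}\Xi,\qquad \dot A'=-2a\sqrt{r_0}\,\dot\phi_0'+O(\delta^{-1/2}\Xi), \tag{22}$$

where the second statement is the variation of (4). Since $|\dot\phi_0'|\le\delta^{-2}\Xi$, we also have $|\dot a|\lesssim\delta^{-2}\Xi$ and $|\dot A'|\lesssim\delta^{-1}\Xi$.

*Step 3: cancellation at the center.* Put $\Gamma=\dot A/A$ and

$$e=\frac{\dot g}g+\frac{\Gamma(v)}2=\frac12\Big(\frac{\dot\nu}{\nu}-\Gamma(v)\Big)-\Big(\frac{\dot r}r-\Gamma(v)\Big).$$

We have $|\Gamma|\lesssim\delta^{-3}\Xi$ and $|\Gamma'|\lesssim\delta^{-4}\Xi$. So the oscillation of $\Gamma$ on $[u,v]$ is $O(\delta^{-3}\Xi\,x/d)$. By (21) and $\int_u^vS\,dv\lesssim r^2x$, the quantities $\dot\nu/\nu$ and $\dot r/r$ differ from $\Gamma(u)$ and from a weighted mean of $\Gamma$, respectively, by at most the same order. Therefore

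$$|e|\lesssim\delta^{-3}\Xi\,\frac xd,\qquad A\Big|\int_u^vegb\,du\Big|\lesssim\delta^{-2}\Xi\Big(\frac xd\Big)^{3/2}. \tag{23}$$

*Step 4: the energy.* The quantity $Y=\dot H-\Gamma H/2$ obeys $Y_u=Ag(\dot b+eb)$. It vanishes at the center and equals $\dot a-\Gamma a/2$ at $u=0$. Put $Z=\int_0^ug\dot b\,du$ and $Y_1=-AZ|_{u=v}$. Then

$$Y=Y_1+AZ-A\int_u^vegb\,du .$$

Evaluating this at $u=0$ shows $|Y_1|\lesssim\delta^{-2}\Xi$. The varied equation for $b$ is

$$\dot b_v=-g(Y_1+AZ)+F,\qquad F=-egH+gA\int_u^vegb\,du+\big(g\sigma-\tfrac12zb\big)^{\displaystyle\cdot} .$$

By (20) and (23), the first two terms of $F$ are $O(\delta^{-2}\Xi\,x^{1/2}d^{-3})$. By Steps 1 and 2, the last is $O(\delta^{-3/2}\Xi+|\dot b|)$. With $l=1+|\ln\delta|$, it follows that

$$\|d^2F\|_{L^2(du)}\lesssim\delta^{-2}l^{1/2}\,\Xi .$$

Since $g\dot b=Z_u$, an integration by parts gives

$$(X^2)'=\frac{\delta^4Y_1^2}{A}-4A\int_0^v d^3Z^2du-2Y_1\int_0^v(d^4-\delta^4)\,g\dot b\,du+2\int_0^vd^4\dot bF\,du .$$

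The second term is nonpositive. In the third, $(d^4-\delta^4)g\lesssim d^{3/2}$, so the integral is $O(l^{1/2}X)$. Hence

$$(X^2)'\lesssim\delta^{-3}\Xi^2+\delta^{-2}l^{1/2}\,\Xi X\lesssim\delta^{-15/4}\Xi^2 .$$

Integrate this and (22), using that $\delta$ decreases with $v$. The result is

$$\Xi(v)^2\lesssim(\delta_1^2N)^2+\int_0^v\delta^{-3/4}\,\Xi^2\,dv .$$

The kernel is integrable up to $v_c$, so $\Xi\lesssim\delta_1^2N$. With (22) this proves the lemma. ∎

*Proof of Theorem 3(i).* At $p_*$, Lemma 5 shows that

$$\ell(\dot\phi_0)=\lim_{v\uparrow v_*}\dot A(v)=-2\int_0^{v_*}a\sqrt{r_0}\,\dot\phi_0'\,dv+O(\delta_1^{5/2}N)$$

exists. Take for $\dot\phi_0'$ a nonnegative bump of fixed shape and height one on $\delta_1/2\le\delta\le\delta_1$. The main term then has size $\delta_1^2$, so $\ell\ne0$ for small $\delta_1$.

Let $h=|p-p_*|$, $\delta_h=K_2h^{1/3}$ and $v_h=v_*-\delta_h$. Move along the segment from $p_*$ to $p$ for as long as

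$$|v_c-v_*|<\delta_h/2,\qquad K_1|\varepsilon|^{1/3}<\delta_h/2 . \tag{24}$$

Then $v_h<v_+$. By Lemma 5, $A(v_h)$ changes by $\Delta A=O(h)$, with a constant independent of $K_2$, and $a(v_h)$ changes by $O(h^{1/2})=o(\delta_h)$. Comparing with (14), for fixed $K_2$ and $h\to0$,

$$v_c-v_*=o(\delta_h),\qquad\varepsilon=\Delta A+o(h).$$

For large $K_2$ this improves (24). By continuity, (24) holds on the whole segment.

Now $\Delta A$ is the integral of $\dot A(v_h)$ over the segment, and $|\dot A'|\lesssim\delta^{-1/2}h$. So we may replace $v_h$ by any fixed $v<v_*$, with error $O((v_*-v)^{1/2}h)$. At that $v$, the function $A$ is smooth in $p$. Letting first $h\to0$ and then $v\to v_*$ gives

$$\varepsilon(p)=\ell(\partial_p\phi_0)\cdot(p-p_*)+o(h).$$

By (4), every nearby zero of $\varepsilon$ has order two, so the same argument applies there. The approximation by fixed $v$ is uniform, so $d\varepsilon$ is continuous on the zero set.

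If $d\varepsilon(p_*)\ne0$, choose coordinates with $\partial_1\varepsilon(p_*)>0$. On each nearby line in the first direction, $\varepsilon$ changes sign and has positive derivative at every zero. So it has exactly one zero there. The zero set is therefore a continuous graph, with continuous derivatives $-\partial_j\varepsilon/\partial_1\varepsilon$.

Finally, for $\varepsilon\ne0$, (14) gives $v_s-v_c\simeq\operatorname{sgn}(\varepsilon)L$. So $a(v_s)$ is nonzero, with the sign of $\alpha\varepsilon$. The divergence of $\phi_c$ follows from (16). ∎

## 4. Extension of the basic scenario: naked singularities

The critical surface above lies inside the set of collapsing data. We now examine the boundary of that set.

Fix $v_1$ and give the space of data the $C^\infty$ topology. By Theorem 1, the data with regular development form the open set $\mathcal N=\{A(v_1)>0\}$. The threshold of collapse is $\partial\mathcal N$.

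Following [11], call a datum *locally naked* if it forms a singularity with $v_s<v_1$ and has no trapped circles in its development. By (4), this holds exactly when $A$ and $a$ vanish on all of $[v_s,v_1]$.

**Theorem 4.** *If two data agree on $[0,v_2]$, and both have $A=0$ on $[v_2,v_1]$, they are equal. Consequently every nonzero perturbation of a locally naked datum supported in $(v_s,v_1)$ produces trapped circles. Locally naked data are meager in $\partial\mathcal N$.*

Instability under particular exterior perturbations was proved in [10]. The new points are that every such perturbation is destabilizing, and that naked data are exceptional within the threshold itself.

*Proof.* On $[v_2,v_1]$ we have $\lambda=S$ and $I=-\sigma$. Label the outgoing rays by their radius $\rho$ at $v_2$. Put $j=\partial r/\partial\rho$ and $m(\rho)=e^{\beta(v_2,\rho)}$. Then

$$D\ln r=\frac Sr,\qquad D\ln j=z,\qquad D\beta=\omega-z,\qquad D\zeta=\Big(\frac S{2r}-z\Big)\zeta+\frac\sigma{2\sqrt r},$$

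where

$$S=\int_0^\rho zj\,d\rho,\qquad\sigma=\int_0^\rho\frac{S\zeta j}{2r^{3/2}}\,d\rho,\qquad\omega=-\int_\rho^{r_0(v_2)}\Big(\frac{\sigma\zeta}{r^{3/2}}+ke^\beta\Big)j\,d\rho .$$

This system does not contain $\phi_0$. Regard it as an ordinary differential equation for

$$\big(\ln(r/\rho),\ \ln j,\ \beta-\ln m,\ \zeta\big)\in(L^\infty)^3\times L^2(m\,d\rho/\rho).$$

The weight $m$ is nondecreasing. So on bounded sets, Cauchy–Schwarz gives $S=O(\rho^2m)$, $\sigma=O(\rho^{3/2}m^{1/2})$ and $\omega=O(1)$. Differences of these quantities obey the same bounds, multiplied by the norm of the difference of the unknowns. The right-hand side is therefore Lipschitz on bounded sets.

Both solutions stay in a bounded set, because (10) and $\int e^\beta\zeta^2dr/r\le2$ bound $S/r$, $z$, $\omega$ and the norm of $\zeta$. They agree at $v_2$, so they coincide by Gronwall's inequality. Since $\sqrt{r_0}\,\phi_0'=-\sigma$ on the initial cone, the data coincide too. Any other continuation of the datum has $A\not\equiv0$ on $[v_2,v_1]$, and hence $A(v_1)<0$ by (4).

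For the last claim, the locally naked data in $\partial\mathcal N$ are covered by countably many of the closed sets

$$\mathcal C_\eta=\{\phi_0\in\partial\mathcal N: A(v_1-\eta)=0\}.$$

Take $\phi_0\in\mathcal C_\eta$ and an arbitrarily small $\chi\ne0$ supported in $(v_1-\eta,v_1)$. The datum $\phi_0+\chi$ has $A(v_1)<0$. So does $\tilde\phi_0+\chi$, for $\tilde\phi_0\in\mathcal N$ close enough to $\phi_0$.

The segment from $\tilde\phi_0$ to $\tilde\phi_0+\chi$ therefore meets $\partial\mathcal N$. Along this segment $A(v_1-\eta)$ is constant and positive, so the meeting point is not in $\mathcal C_\eta$. Thus $\mathcal C_\eta$ is nowhere dense in $\partial\mathcal N$. ∎

By Baire's theorem, a generic threshold datum has its singularity on the last ray, $v_s=v_1$. In particular, no relatively open piece of the threshold consists of locally naked data. The local picture proposed in [11] therefore fails for smooth data. This does not conflict with the $C^3$ families constructed there, and we make no claim about the global problem with reflection at infinity.

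## 5. Conclusions

We close by separating what has been proved from what has not.

### 5.1 Summary

Equations (4) and (13) isolate the part of the dynamics that becomes singular. In them, the cosmological constant enters only through coefficients that remain regular at the singularity.

A simple zero of $A$ gives a stable Friedmann crunch. A zero of $A$ that coincides with a simple zero of $a$ gives $\mathcal G_2$. This coincidence has codimension one, and it separates collapse with $\phi\to+\infty$ from collapse with $\phi\to-\infty$. Near it, the evolution is described by the universal functions (6), with $\gamma=4/3$ and $\gamma_M=8/11$. The value of $\gamma$ is the inverse of the growth rate found in [8], as the general scenario predicts.

### 5.2 Outlook

Singularities with $a(v_s)=a'(v_s)=0$ are not classified here. By Theorem 2, they include all smooth singularities asymptotic to $\mathcal G_n$ with $n\ge3$. They satisfy one more equation than data of order two, but I have not proved that they have codimension two.

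It also remains to explain why simulations resemble $\mathcal G_4$ over the range of fine-tuning reached so far. Computing $a(v)$ for those data would show whether this is a transient.

Finally, the proof relies on the fact that, for $\Lambda=0$, the wave equation in 2+1 dimensions does not feel gravity. It does not extend to Choptuik's solution in 3+1 dimensions.
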